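# Symbolic powers with very many generators: a counterexample to the Dao–Montaño conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dao and Montaño conjectured that the $n$-th symbolic power of an ideal in a $d$-dimensional local ring has $O(n^{d-1})$ generators. We disprove this over every field, for homogeneous prime ideals in polynomial rings. The largest possible growth exponent in $d$ variables is $2^{\Theta(d)}$, and the same is true for the degrees of the generators. We also construct divisorial filtrations whose fiber cones have infinitely many minimal primes. Thus both of Cutkosky's finiteness theorems for fiber cones in dimension two fail in higher dimension, even on regular local rings.

## 1. Introduction

Let $(R,\mathfrak m)$ be a Noetherian local domain of dimension $d$. A *divisorial filtration* of $R$ has the form $I_n=\{f: v_i(f)\ge na_i \text{ for all } i\}$, for finitely many divisorial valuations $v_i$ and positive rational numbers $a_i$. The basic example is the filtration by symbolic powers $P^{(n)}=P^nR_P\cap R$ of a nonzero prime $P$ with $R_P$ regular.

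The *fiber cone* of the filtration is $\bigoplus_n I_n/\mathfrak mI_n$. Its Hilbert function is the minimal number of generators $\mu(I_n)$. If the Rees algebra $\bigoplus_n I_n$ is Noetherian, then:

1. the fiber cone has Krull dimension at most $d$;
2. $\mu(I_n)=O(n^{d-1})$;
3. the fiber cone has finitely many minimal primes.

The Rees algebra is often not Noetherian, and one wants to know which of these properties survive.

### Previous results

Property 1 always holds, by Cutkosky and Sarkar [CS]. For normal excellent rings of dimension two, Cutkosky proved properties 2 and 3 [C1] and described Proj of the Rees algebra completely [C2]. In [C3] he showed that this Proj can fail to be Noetherian in dimension three, and that property 3 can fail for filtrations that are not divisorial.

For symbolic powers, property 2 is a conjecture of Dao and Montaño. The *symbolic analytic spread* of an ideal $I$ is
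$$s\ell(I)=\inf\{t:\mu(I^{(n)})=O(n^{t-1})\}.$$

**Conjecture** ([DM, Conjecture 5.1]). $s\ell(I)\le\dim R$.

For regular $R$, the conjecture is known when the symbolic Rees algebra is Noetherian and when $\dim R/I\le2$. The bound $s\ell(I)\le d+1$ is known when $\dim R/I\le 3$. See Dutta [D] and [DM].

Montaño [M] recently proved that $s\ell(I)$ is finite for rings essentially of finite type over a field, and raised the conjecture again. In a polynomial ring in $d$ variables, his proof shows that
$$I^{(n)}\text{ is generated in degrees }O\big(n^{2^{d+1}}\big),\qquad \mu(I^{(n)})=O\big(n^{d\,2^{d+1}}\big).\tag{1}$$

Herzog, Hoa and Trung [HHT] asked whether the regularity of the symbolic powers of a homogeneous ideal grows linearly. This was recently answered negatively in [Reg], using ideals of height two in five variables.

### New results

Write $\omega(I)$ for the largest degree of a minimal generator of a homogeneous ideal $I$.

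**Theorem A.** *Let $k$ be any field, let $r\ge0$, and let $d\ge 2r+134$. There are a homogeneous prime ideal $P$ in the standard graded polynomial ring in $d$ variables over $k$, and a constant $c>0$, such that for all $n\ge1$,*
$$\mu(P^{(n)})\ge c\,n^{2^r},\qquad \operatorname{reg}P^{(n)}\ge\omega(P^{(n)})\ge c\,n^{2^r/d}.$$

Take $r=\lfloor d/2\rfloor-67$. Then $2^r>d$ for $d\ge150$. Together with (1), this gives the following.

**Corollary.** *The Dao–Montaño conjecture fails for a prime ideal of $k[z_1,\dots,z_d]_{(z_1,\dots,z_d)}$, for every field $k$ and every $d\ge150$. The supremum $\sigma(d)$ of $s\ell(P)$ over the primes of this ring satisfies*
$$2^{\lfloor d/2\rfloor-67}\le\sigma(d)-1\le d\,2^{d+1}.$$

So both exponents in (1) must be exponential in $d$, even for primes. In particular, no single power of $n$ bounds the regularity of symbolic powers of all homogeneous primes. The stronger inequalities asked about in [DM, §5], such as $s\ell(I)\le\ell(I)$, also fail.

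Theorem A comes from a general statement: the symbolic powers of one prime can simulate any linear system whose coefficients involve $x_1^n$ and $x_2^n$. Here $\mu$ counts generators locally at the origin.

**Theorem B.** *Let $S=k[x_1,x_2,z_1,\dots,z_m]$. Let $\Phi$ be a matrix of any size over $S[Y_1,Y_2]$, and put $\Phi_n=\Phi(x_1^n,x_2^n)$. There are a polynomial ring $T$ over $S$ in at most $126$ new variables, a prime $P\subset T$, and a constant $C$ such that*
$$\mu(\ker\Phi_n)\le C\,\mu(P^{(6n+3)})\qquad\text{for all }n\ge1.$$

Finally, property 3 fails too.

**Theorem C.** *Let $k$ be algebraically closed. In each of the following cases there are a local domain $R$, essentially of finite type over $k$, and a prime $P$ such that $\bigoplus_nP^{(n)}/\mathfrak mP^{(n)}$ has infinitely many minimal primes:*

- *(a) $R$ is normal of dimension $4$ and $P$ has height one;*
- *(b) $R$ is regular of dimension $21$.*

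*In both cases the closed fiber of $\operatorname{Proj}\bigoplus_nP^{(n)}\to\operatorname{Spec}R$ has infinitely many irreducible components.*

We have not tried to minimize the numbers $150$ and $21$. We do not know whether property 3 holds in dimension three.

### Method and credits

Section 3 encodes several multiplicity conditions in the symbolic powers of one prime. It is a version of Nagata's construction [N], as interpreted by Mukai [Mu], combined with Roberts's passage from invariant rings to symbolic powers [R].

Section 4 produces the function $x^n$ from nine points on a triangle. Using a non-torsion line bundle on a cubic is a classical idea of Rees and Zariski, and cubic pencils also appear in [Reg].

Section 5 combines these to prove Theorem B. Its reduction to three columns is in the spirit of Bruns's theorem on three-generated ideals [B].

Section 6 proves Theorem A by repeated squaring. This idea is due to Mayr and Meyer [MM], and the rate of two variables per squaring is due to Yap [Y]. We give a short direct version. Section 7 proves Theorem C.

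## 2. Counting generators

For a polynomial ring $S$ over $k$, let $\mathfrak m_S$ be the ideal generated by the variables. For a finitely generated $S$-module $M$, put
$$\mu(M)=\mu_S(M)=\dim_kM/\mathfrak m_SM.$$
This is the minimal number of generators of $M_{\mathfrak m_S}$. For a homogeneous ideal in the standard grading, it is also the global minimal number of generators. It does not increase on passing to a quotient module. If some variables annihilate $M$, it can be computed over the polynomial ring in the remaining variables.

**Lemma 2.1.** *Let $T=S[v_1,\dots,v_p]$ be $\mathbb N^h$-graded, with $S$ in degree $0$ and each $v_i$ homogeneous of nonzero degree. Let $J\subset T$ be a homogeneous ideal and let $\beta\in\mathbb N^h$. Suppose that whenever $J_\alpha\neq0$, there are at most $C$ monomials in the $v_i$ of degree $\beta-\alpha$. Then $\mu_S(J_\beta)\le C\mu_T(J)$.*

*Proof.* Choose homogeneous $f_1,\dots,f_s\in J$ whose classes form a basis of $J/\mathfrak m_TJ$. After localizing $S$ at $\mathfrak m_S$, they generate $J$, by Nakayama's lemma and induction on the degree. Hence $(J_\beta)_{\mathfrak m_S}$ is generated by the products of the $f_i$ with monomials of degree $\beta-\deg f_i$. There are at most $Cs$ such products. ∎

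## 3. One prime encodes many multiplicity conditions

Let $S$ be a polynomial ring over $k$ with fraction field $K$. Let $u$ be a column of $q$ new variables. For a subspace $\Lambda\subset K^q$, choose a matrix $B$ over $S$ whose columns form a basis of $\Lambda$.

For a form $F\in K[u]$ of degree $D$, let $\deg_\Lambda F$ be the degree of $F(u+By)$ in the variables $y$. It does not depend on $B$. Using coordinates adapted to $\Lambda$, one sees that:

- $\deg_\Lambda F\le D-1$ if and only if $F$ vanishes identically on $\Lambda$;
- for a line $\Lambda=Kp$, we have $\deg_\Lambda F\le D-a$ if and only if $F$ has multiplicity at least $a$ at the point $p\in\mathbb P^{q-1}_K$.

Fix subspaces $\Lambda_1,\dots,\Lambda_s$. For $D\in\mathbb N$ and $b\in\mathbb N^s$, define the $S$-module
$$M(D;b)=\{F\in S[u]_D:\ \deg_{\Lambda_i}F\le b_i\text{ for all }i\}.$$

**Proposition 3.1.** *There are a polynomial ring $T$ over $S$ in $q+\sum_i(\dim\Lambda_i+1)$ new variables, an $\mathbb N^{1+s}$-grading of $T$, and a homogeneous prime $P\subset T$ such that, for all $D$ and $b$,*
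$$M(D;b)\cong(P^{(D)})_{(D;b)}\qquad\text{and}\qquad\mu_S(M(D;b))\le\mu_T(P^{(D)}).$$

*Proof.* Let $B_i$ be a basis matrix for $\Lambda_i$ with entries in $S$, and let $y_i$ be a column of $\dim\Lambda_i$ variables. Put
$$T=S[u,y_1,\dots,y_s,t_1,\dots,t_s],\qquad \xi=u+\sum_it_i^{-1}B_iy_i.$$
The ring $T[t_1^{-1},\dots,t_s^{-1}]$ is a polynomial ring in the entries of $\xi$ over $S[y,t^{\pm1}]$. These entries generate a prime $Q$ all of whose positive powers are primary. Put $P=Q\cap T$. Then $P$ is prime and $P^{(D)}=Q^D\cap T$.

Let $e_1,\dots,e_s$ be the standard basis of $\mathbb Z^s$. Give $S$ degree zero, and set
$$\deg u=(1;0),\qquad\deg y_i=(1;e_i),\qquad\deg t_i=(0;e_i).$$
Then $\xi$ has degree $(1;0)$. The ideal $Q^D$ has an $S$-basis consisting of the monomials $\xi^\alpha y^\beta t^\gamma$ with $|\alpha|\ge D$. Such a monomial has degree $(D;b)$ exactly when $|\alpha|=D$, $\beta=0$ and $\gamma=b$. Therefore
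$$(Q^D)_{(D;b)}=\{t^bF(\xi):F\in S[u]_D\}.$$

The element $t^bF(\xi)$ lies in $T$ if and only if, for each $i$, the polynomial $F(u+\sum_jB_jy_j)$ has degree at most $b_i$ in $y_i$. That degree equals $\deg_{\Lambda_i}F$, because the substitution $u\mapsto u+\sum_{j\ne i}B_jy_j$ is an automorphism preserving degrees in $y_i$. Thus $F\mapsto t^bF(\xi)$ is the required isomorphism.

Every nonzero homogeneous element of $P^{(D)}$ has first degree at least $D$. There is at most one monomial of any degree $(0;\gamma)$. So Lemma 2.1 applies with $C=1$. ∎

## 4. Nine points on a triangle

Let $x$ be an indeterminate. Over $k(x)$, consider the binary cubics
$$\varphi(s,t)=(s+xt)(s+x^2t)(s+x^{-3}t),\qquad\psi(s,t)=(s+xt)(s+x^2t)(s+x^{-2}t).$$
Each has three distinct roots, and neither vanishes at $(1,\pm1)$. Also
$$\varphi(1,0)=\varphi(0,1)=\psi(1,0)=1,\qquad\psi(0,1)=x.$$
Define a set of nine points of $\mathbb P^2_{k(x)}$ by
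$$Z=\{u_2=\varphi(u_0,u_1)=0\}\cup\{u_0=\varphi(u_1,u_2)=0\}\cup\{u_1=\psi(u_2,u_0)=0\}.$$
They are smooth points of the triangle $u_0u_1u_2=0$.

Let $V_n$ be the $k(x)$-space of forms of degree $3n+1$ with multiplicity at least $n$ at every point of $Z$. Let $E_n(x)\subset V_n$ be the subspace of forms that also vanish at a tenth point, $(0,1,-1)$. Put
$$p_0=(1,0,0),\qquad p_1=(0,1,0),\qquad p_+=(1,1,0),\qquad p_*=(1,0,1).$$

**Lemma 4.1.** *For $n\ge1$, the map $E_n(x)\to k(x)^2$ given by $F\mapsto(F(p_0),F(p_1))$ is surjective. There are nonzero $\kappa_n,\lambda_n\in k(x)$ such that every $F\in E_n(x)$ satisfies*
$$F(p_+)=\kappa_n\big(F(p_0)+F(p_1)\big),\qquad F(p_*)=\lambda_n\big(F(p_0)+x^nF(p_1)\big).$$

*Proof.* For $F\in V_n$, let $c_i$ be the coefficient of $u_i^{3n+1}$. The restriction of $F$ to each side of the triangle is divisible by the $n$-th power of the corresponding cubic. Comparing the extreme coefficients gives
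$$\begin{aligned}
F(u_0,u_1,0)&=\varphi(u_0,u_1)^n(c_0u_0+c_1u_1),\\
F(0,u_1,u_2)&=\varphi(u_1,u_2)^n(c_1u_1+c_2u_2),\\
F(u_0,0,u_2)&=\psi(u_2,u_0)^n(c_2u_2+x^{-n}c_0u_0).
\end{aligned}\tag{2}$$

Consider $c=(c_0,c_1,c_2):V_n\to k(x)^3$. If $c(F)=0$, then (2) shows that $F=u_0u_1u_2G$. Here $G\in V_{n-1}$, since the triangle is smooth at the points of $Z$. Thus
$$\dim V_n\le\dim V_{n-1}+\operatorname{rank}c.$$
As $\dim V_0=3$, induction gives $\dim V_{n-1}\le3n$. On the other hand, counting conditions gives
$$\dim V_n\ge\binom{3n+3}2-9\binom{n+1}2=3n+3.$$
Hence $c$ is surjective.

By (2), the subspace $E_n(x)$ is defined by $c_1=c_2$. Since $F(p_0)=c_0$ and $F(p_1)=c_1$, the first assertion follows. The two formulas follow from (2), with $\kappa_n=\varphi(1,1)^n$ and $\lambda_n=x^{-n}\psi(1,1)^n$. ∎

## 5. Proof of Theorem B

Let $S=k[x_1,x_2,z]$, where $z$ is any finite set of variables, and let $K$ be its fraction field. For $\varepsilon\in\{0,1\}^2$, write $x^{n\varepsilon}=x_1^{n\varepsilon_1}x_2^{n\varepsilon_2}$. We first treat one equation in three unknowns.

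**Proposition 5.1.** *Given four vectors $A_\varepsilon\in S^3$, indexed by $\varepsilon\in\{0,1\}^2$, put*
$$N_n=\Big\{v\in S^3:\sum_\varepsilon x^{n\varepsilon}A_\varepsilon\cdot v=0\Big\}.$$
*There is a prime $P$ in a polynomial ring over $S$ in at most $122$ new variables such that $\mu(N_n)\le\mu(P^{(6n+3)})$ for all $n\ge1$.*

*Proof.* **Step 1: the subspaces.** We apply Proposition 3.1 to
$$K^{18}=K^3\oplus K^3\oplus(K^3)^4,$$
with coordinates $u'$, $u''$ and $w=(w_\varepsilon)_\varepsilon$ on the three blocks. Put $D=6n+3$. We use the following subspaces and bounds. Only the bounds depend on $n$.

- **(a)** The ten lines in the first block given by the ten points of Section 4 with $x=x_1$, and the ten lines in the second block given by those points with $x=x_2$. The bound is $2n+1$ for the points of $Z$, and $3n$ for the tenth point.
- **(b)** For each $\delta\in\{0,1\}^2$, the space $Kp_{\delta_1}\oplus Kp_{\delta_2}\oplus\{w:w_\delta=0\}$, with bound $D-1$.
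- **(c)** The space $Kp_+\oplus Kp_+\oplus\{w:\sum_\varepsilon w_\varepsilon=0\}$, with bound $D-1$.
- **(d)** The space $Kp_*\oplus Kp_*\oplus K\cdot(A_\varepsilon)_\varepsilon$, with bound $D-1$.

The spaces in (b) and (c) have dimension $11$, and the space in (d) has dimension at most $3$. So the number of new variables is at most
$$18+20\cdot2+5\cdot12+4=122.$$

Each of these subspaces is a direct sum of subspaces of the three blocks. Hence $M(D;b)$ is graded by the degrees in $u'$, $u''$ and $w$. Let $M_n$ be its direct summand of tridegree $(3n+1,3n+1,1)$. By Proposition 3.1, it suffices to find a surjection $M_n\to N_n$.

Write a form of this tridegree as
$$F=\sum_\varepsilon F_\varepsilon(u',u'')\cdot w_\varepsilon,$$
where each $F_\varepsilon$ is a vector of three forms over $S$.

**Step 2: the conditions (a).** Put
$$\mathcal E'=E_n(x_1)\cap k[x_1][u'],\qquad\mathcal E''=E_n(x_2)\cap k[x_2][u''].$$
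The first ten conditions are linear equations over $k[x_1]$ on the coefficients with respect to $u'$. The other ten are linear equations over $k[x_2]$ on the coefficients with respect to $u''$. Together they say exactly that every entry of every $F_\varepsilon$ lies in
$$\mathcal E=\mathcal E'\otimes_k\mathcal E''\otimes_kk[z].$$

For $G\in\mathcal E$, put $c_\delta(G)=G(p_{\delta_1},p_{\delta_2})\in S$. Applying Lemma 4.1 in each factor gives
$$G(p_+,p_+)=\kappa\sum_\delta c_\delta(G),\qquad G(p_*,p_*)=\lambda\sum_\delta x^{n\delta}c_\delta(G),\tag{3}$$
where $\kappa,\lambda\in K^\times$ do not depend on $G$.

The image of $c=(c_\delta):\mathcal E\to S^4$ is
$$\Gamma=\Gamma'\otimes_k\Gamma''\otimes_kk[z],$$
where $\Gamma'\subset k[x_1]^2$ and $\Gamma''\subset k[x_2]^2$ are the images of $\mathcal E'$ and $\mathcal E''$ under evaluation at $p_0,p_1$. Both have rank two, by Lemma 4.1.

Thus $\Gamma'$ meets the $i$-th coordinate axis in a nonzero principal ideal $(\gamma_i')$ of $k[x_1]$, for $i=0,1$. Define $\gamma_i''\in k[x_2]$ in the same way. Tensor products of $k$-subspaces intersect factor by factor. So, for the basis vector $e_\delta\in S^4$,
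$$\Gamma\cap Se_\delta=\gamma'_{\delta_1}\gamma''_{\delta_2}Se_\delta.$$
Let $\gamma\neq0$ be a least common multiple of these four products. Then, for $g\in S$,
$$ge_\delta\in\Gamma\text{ for all }\delta\quad\Longleftrightarrow\quad g\in\gamma S.\tag{4}$$

**Step 3: the remaining conditions.** Assume (a). Conditions (b), (c) and (d) say that $F$ vanishes on the given subspaces.

Condition (b) says that $c_\delta(F_\varepsilon)=0$ whenever $\delta\neq\varepsilon$. Assume this, and put $v_\varepsilon=c_\varepsilon(F_\varepsilon)\in S^3$.

By (3), condition (c) then says that $\sum v_\varepsilon\cdot w_\varepsilon=0$ whenever $\sum w_\varepsilon=0$. Equivalently, all four $v_\varepsilon$ equal one vector $v$.

Given this, (3) shows that condition (d) says $\sum x^{n\varepsilon}A_\varepsilon\cdot v=0$, that is, $v\in N_n$.

We obtain an $S$-linear map $M_n\to N_n$, $F\mapsto v$. By (4), its image lies in $N_n\cap\gamma S^3$. Conversely, let $v\in N_n\cap\gamma S^3$. By (4), there are $F_\varepsilon\in\mathcal E^3$ with $c_\varepsilon(F_\varepsilon)=v$ and $c_\delta(F_\varepsilon)=0$ for $\delta\ne\varepsilon$. The resulting form $F$ satisfies (a)–(d) and maps to $v$.

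The image is therefore $N_n\cap\gamma S^3=\gamma N_n$, which is isomorphic to $N_n$. ∎

*Proof of Theorem B.* We first reduce to matrices of total degree at most one in $Y_1,Y_2$. Write $\Phi=\sum_{0\le i,j\le h}Y_1^iY_2^j\Phi^{ij}$ with $\Phi^{ij}$ over $S$. Replace $\Phi v=0$ by the following system in unknown vectors $v_{ij}$, $0\le i,j\le h$:
$$v_{i+1,0}=Y_1v_{i,0},\qquad v_{i,j+1}=Y_2v_{ij},\qquad\sum_{i,j}\Phi^{ij}v_{ij}=0.$$
For every $n$, the two solution modules are isomorphic.

So assume that $\Phi=(f_{ij})_{0\le i\le p,\ 0\le j\le N}$ has degree at most one in $Y_1,Y_2$. Put $S'=S[\rho_0,\rho_1,\tau_0,\tau_1]$, and define
$$G_n=\sum_{i,j}f_{ij}(x_1^n,x_2^n)\,\rho_0^{N-j}\rho_1^j\,\tau_0^{p-i}\tau_1^i,\qquad J_n=(\rho_0^{N+1},\rho_1^{N+1}):G_n.$$
The ideal $J_n\subset S'$ is bigraded by the degrees in $\rho$ and in $\tau$.

An element of bidegree $(N,0)$ has the form $H=\sum_jv_j\rho_0^j\rho_1^{N-j}$ with $v\in S^{N+1}$. It satisfies
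$$HG_n\equiv(\rho_0\rho_1)^N\sum_i(\Phi_nv)_i\,\tau_0^{p-i}\tau_1^i\pmod{(\rho_0^{N+1},\rho_1^{N+1})}.$$
Hence $(J_n)_{(N,0)}\cong\ker\Phi_n$. Lemma 2.1 gives
$$\mu_S(\ker\Phi_n)\le(N+1)\,\mu_{S'}(J_n).$$

Finally, $J_n$ is a quotient of the kernel of the row $(G_n,\rho_0^{N+1},\rho_1^{N+1})$. Proposition 5.1 applies to this row over $S'$. In total we have added at most $4+122=126$ variables. ∎

## 6. Repeated squaring and the proof of Theorem A

**Lemma 6.1.** *Let $A$ be a commutative ring, let $f,v,v'\in A$, and let $e\ge1$. Then $v'=f^ev$ if and only if there are $V,V',H\in A[a,b]$ such that $V(0,0)=v$, $V'(0,0)=v'$ and*
$$a^eV'-b^eV=(b-fa)H.$$

*Proof.* If $v'=f^ev$, take $V=v$ and $V'=v'$, and note that $b-fa$ divides $(fa)^e-b^e$. Conversely, substitute $b=fa$, cancel $a^e$, and set $a=0$. ∎

**Lemma 6.2.** *For $e\ge1$, the ideal $J=(a^e,b^e):(sa-tb)$ of $k[a,b,s,t]$ satisfies $\mu(J)\ge e$.*

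*Proof.* Put $\bar J=J/(a^e,b^e)$. For $0\le j<e$, let
$$h_j=(ab)^{e-1-j}\sum_{i=0}^j(sa)^i(tb)^{j-i}.$$
Then $(sa-tb)h_j=(ab)^{e-1-j}\big((sa)^{j+1}-(tb)^{j+1}\big)\in(a^e,b^e)$. The $h_j$ are nonzero in $\bar J$ and have different degrees in $s,t$, so they are linearly independent. Each has total degree $2e-2$. It suffices to show that $\bar J$ vanishes in lower degrees.

The module $\bar J$ is graded by $\mathbb Z^4$ modulo the exponent vector of $sa/tb$. A nonzero homogeneous element for this grading has the form $\sum_{i=0}^l\lambda_im_i$. Here $\lambda_i\in k$, $\lambda_0\lambda_l\ne0$, and the $m_i=m_0(sa/tb)^i$ are monomials outside $(a^e,b^e)$.

In its product with $sa-tb$, the terms $sa\,m_l$ and $tb\,m_0$ cannot cancel against other terms. So both lie in $(a^e,b^e)$. It follows that $m_l$ has $a$-exponent $e-1$ and that $m_0$ has $b$-exponent $e-1$. Then $m_0$ has $a$-exponent $e-1-l$ and $t$-exponent at least $l$. Its total degree is therefore at least $2e-2$. ∎

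**Proposition 6.3.** *For each $r\ge0$, there are a polynomial ring $S$ in $2r+6$ variables, two of which are $x_1,x_2$, and a matrix $\Phi$ over $S[Y_1,Y_2]$ such that $\mu(\ker\Phi_n)\ge n^{2^r}$ for all $n\ge1$.*

*Proof.* Define
$$R_0=k[a_0,b_0,s,t],\qquad R_i=R_{i-1}[a_i,b_i]\quad(1\le i\le r+1).$$
Put $S=R_{r+1}$, $x_1=a_{r+1}$ and $x_2=b_{r+1}$. Let $\pi_i:S\to R_i$ be the retraction that kills $a_j$ and $b_j$ for $j>i$.

Call a sequence of submodules $L_n\subset R_i^q$ *definable* if there is one matrix $\Phi$ over $S[Y_1,Y_2]$ such that, for all $n$, the preimage $\pi_i^{-1}(L_n)\subset S^q$ is the projection of $\ker\Phi_n$ to its first $q$ coordinates. In that case $L_n$ is a quotient of $\ker\Phi_n$, so $\mu(L_n)\le\mu(\ker\Phi_n)$.

Call a sequence of elements $f_n\in R_i$ *computable in $R_i$* if the sequence of graphs $\{(v,f_nv):v\in R_i\}$ is definable. We use three rules.

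**(i)** Constant sequences are computable in every $R_i$. Indeed, $\ker\pi_i$ is finitely generated, so a congruence modulo $\ker\pi_i$ is a linear equation over $S$ with auxiliary unknowns. Also, $x_1^n$ and $x_2^n$ are computable in $S$.

**(ii)** Take a finite homogeneous linear system over $R_i$, of fixed size, whose coefficients are computable in $R_i$. Then any coordinate projection of its solution module is definable. To see this, lift the unknowns to $S$, introduce a new unknown for each product of a coefficient with an unknown, and append the systems defining the corresponding graphs. The original equations become congruences modulo $\ker\pi_i$ with constant coefficients.

**(iii)** If $L_n\subset R_i^q$ is definable, then so is its image in $R_{i-1}^q$ under $a_i,b_i\mapsto0$. Indeed, the preimage of that image in $S^q$ is $\pi_i^{-1}(L_n)+a_iS^q+b_iS^q$.

These rules imply the following.

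> $(*)$ Let $e_n\ge1$ and $f_n\in R_{i-1}$. If $a_i^{e_n}$, $b_i^{e_n}$ and $f_n$ are computable in $R_i$, then $f_n^{e_n}$ is computable in $R_{i-1}$.

To prove $(*)$, consider the pairs $(V,V')\in R_i^2$ for which there are $H,H'\in R_i$ with
$$a_i^{e_n}V'-b_i^{e_n}V=b_iH-a_iH',\qquad H'=f_nH.$$
They form a definable sequence by (ii). By Lemma 6.1, its image in $R_{i-1}^2$ is the graph of $f_n^{e_n}$. Now apply (iii).

We claim that, for $0\le j\le r$ and every $f\in R_{r-j}$, the sequence $f^{\,n^{2^j}}$ is computable in $R_{r-j}$.

For $j=0$, use (i) and apply $(*)$ with $i=r+1$, $e_n=n$ and $f_n=f$.

Suppose the claim holds for some $j<r$. Put $i=r-j$ and $e_n=n^{2^j}$, and let $f\in R_{i-1}$. By hypothesis, $a_i^{e_n}$, $b_i^{e_n}$ and $f_n=f^{e_n}$ are computable in $R_i$. By $(*)$, $f^{e_n^2}$ is computable in $R_{i-1}$. This proves the claim.

In particular, with $e=n^{2^r}$, the sequences $a_0^e$ and $b_0^e$ are computable in $R_0$. By (ii), the sequence of ideals $(a_0^e,b_0^e):(sa_0-tb_0)$ is definable. Lemma 6.2 completes the proof. ∎

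*Proof of Theorem A.* By Proposition 6.3 and Theorem B, there are a polynomial ring $T_0$ in at most $2r+132$ variables, a prime $P_0\subset T_0$, and a constant $C$ with
$$\mu(P_0^{(6n+3)})\ge n^{2^r}/C\qquad(n\ge1).$$

*Passing to all exponents.* Let $T_1=T_0[w]$ and $P_1=P_0T_1+(w)$. With the convention $P_0^{(i)}=T_0$ for $i\le0$, we have
$$P_1^{(m)}=\bigoplus_{j\ge0}P_0^{(m-j)}w^j.$$
Indeed, the right side is $P_1$-primary and agrees with $P_1^m$ after inverting $T_0\setminus P_0$. Grade $T_1$ by the degree in $w$. Lemma 2.1 gives $\mu(P_0^{(i)})\le\mu(P_1^{(m)})$ for all $i\le m$. Hence
$$\mu(P_1^{(m)})\ge\frac1C\Big\lfloor\frac{m-3}6\Big\rfloor^{2^r}\qquad(m\ge9).$$

*Homogenizing.* Let $P\subset T_1[h]$ be the homogenization of $P_1$ for the standard grading. It is a homogeneous prime not containing $h$. Dividing the variables of $T_1$ by $h$ identifies $P[h^{-1}]$ with $P_1[h^{\pm1}]$. Symbolic powers commute with localization and with Laurent polynomial extension. So setting $h=1$ maps $P^{(m)}$ onto $P_1^{(m)}$.

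The homogeneous ideal $P^{(m)}$ is globally generated by $\mu(P^{(m)})$ elements. Therefore $\mu(P^{(m)})\ge\mu(P_1^{(m)})$, and $\mu(P^{(m)})\ge c\,m^{2^r}$ for all $m\ge1$ and a suitable $c>0$.

We have used at most $2r+134$ variables. Adjoining unused variables brings the number to $d$ without changing $\mu$.

*Degrees.* A nonzero proper homogeneous ideal $I$ in $d$ variables satisfies
$$\mu(I)\le(\omega(I)+1)^d\le(2\,\omega(I))^d,$$
because its minimal generators are linearly independent polynomials of degree at most $\omega(I)$. After decreasing $c$, this gives the bound on $\omega(P^{(m)})$. The inequality $\operatorname{reg}I\ge\omega(I)$ always holds. ∎

## 7. Proof of Theorem C

It suffices to find infinitely many homogeneous elements $\sigma_m$ of positive degree in the fiber cone such that
$$\text{no }\sigma_m\text{ is nilpotent, but }\sigma_m\sigma_l\text{ is nilpotent for all }m\neq l.\tag{5}$$
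Indeed, each $\sigma_m$ then lies outside some minimal prime, and no prime omits two of them. Also, the sets $D_+(\sigma_m)$ are pairwise disjoint nonempty open subsets of the closed fiber of Proj.

Choose a pencil of plane cubics with nine distinct base points and with all members integral. A general pencil has these properties, since the non-integral cubics have codimension two.

Let $X$ be the blowup of the nine points. Write $E_1,\dots,E_9$ for the exceptional curves, $H$ for the class of a line, and $f=-K_X=3H-\sum E_i$ for the class of a fiber of $X\to\mathbb P^1$. It is classical that $X$ has infinitely many $(-1)$-curves. We need the following explicit form of this fact. Put
$$\alpha=E_1-E_2,\qquad C_m=E_9+m\alpha+m^2f\qquad(m\ge0).$$

**Lemma 7.1.** *Each $C_m$ is the class of an irreducible $(-1)$-curve. If $|m-l|\ge3$, then $C_m+C_l$ is ample.*

*Proof.* Let $Z$ be an irreducible curve on $X$. If $Z\cdot f=0$, then $Z$ is a whole fiber and $Z^2=0$. Otherwise adjunction gives $Z^2=2p_a(Z)-2+Z\cdot f\ge-1$. So every irreducible curve with $Z^2<0$ is a $(-1)$-curve with $Z\cdot f=1$.

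Direct computation gives
$$C_m\cdot f=1,\qquad C_m\cdot C_l=(m-l)^2-1.$$
Riemann–Roch gives $\chi(C_m)=1$. Also $h^2(C_m)=h^0(-f-C_m)=0$, since $f$ is nef. So $C_m$ is effective. As $C_m\cdot f=1$, we have $C_m\sim Z+jf$ with $Z$ irreducible, $Z\cdot f=1$ and $j\ge0$. Then $-1=Z^2+2j$ forces $j=0$.

Now let $|m-l|\ge3$ and $L=C_m+C_l$. Then $L\cdot C_m=L\cdot C_l>0$ and $L^2>0$. By the Nakai–Moishezon criterion, it remains to exclude an irreducible curve $Z$ disjoint from both $C_m$ and $C_l$.

By the Hodge index theorem, such a $Z$ has $Z^2<0$, so $Z^2=-1$ and $Z\cdot f=1$. The same theorem shows that $\|\eta\|=\sqrt{-\eta^2}$ is a seminorm on $f^\perp$. Hence
$$\sqrt2\,|m-l|=\|C_m-C_l\|\le\|C_m-Z\|+\|Z-C_l\|=2\sqrt2,$$
a contradiction. ∎

*Proof of (a).* Let $A$ be a multiple of $C_0+C_3$ so large that $A$ and
$$H_1=A+f+\alpha,\qquad H_2=A+f-\alpha$$
are all very ample. Represent $A$ by a smooth irreducible curve. The ring
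$$R=\bigoplus_{a,b\ge0}H^0(X,aH_1+bH_2)$$
is a finitely generated normal domain of dimension $4$. Let $\mathfrak m$ be its homogeneous maximal ideal.

Order of vanishing along $A$, minimized over homogeneous components, defines a valuation with value group $\mathbb Z$ that is nonnegative on $R$. Its center $P$ has height one, because $R/P$ has fraction field $k(A)(T_1,T_2)$. Since $R$ is normal, its valuation ring is $R_P$. Thus
$$P^{(n)}=\bigoplus_{a,b\ge0}H^0(X,aH_1+bH_2-nA).$$
Localizing at $\mathfrak m$ does not change the fiber cone, so we work with the graded ring $R$.

The classes $H_1,H_2,-A$ form a basis of the rational span of $E_9,\alpha,f$. In this basis $f$ has coordinates $(\frac12,\frac12,1)$, and $C_m/m^2\to f$. So for all large $m$ there are positive integers $j_m,a_m,b_m,n_m$ with
$$j_mC_m\sim a_mH_1+b_mH_2-n_mA.$$
Let $\sigma_m\in P^{(n_m)}$ be a section of this class with divisor $j_mC_m$. We check (5) for large $m$ divisible by $3$.

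Suppose $\sigma_m^N\in\mathfrak mP^{(Nn_m)}$. Then $Nj_mC_m-aH_1-bH_2$ is effective for some nonzero $(a,b)\in\mathbb N^2$. This is impossible, since $h^0(Nj_mC_m)=1$ while $h^0(aH_1+bH_2)\ge2$. So $\sigma_m$ is not nilpotent in the fiber cone.

For $m\neq l$, the element $\sigma_m^{j_l}\sigma_l^{j_m}$ is a section of the ample class $L=j_mj_l(C_m+C_l)$, and its degree $a$ is positive. Apply Serre vanishing to the kernel of the surjection $H^0(H_1)\otimes\mathcal O_X(-H_1)\to\mathcal O_X$. It shows that
$$H^0(H_1)\otimes H^0(NL-H_1)\longrightarrow H^0(NL)$$
is surjective for $N\gg0$. As $H^0(H_1)\subset\mathfrak m$, a power of $\sigma_m^{j_l}\sigma_l^{j_m}$ vanishes in the fiber cone. So $\sigma_m\sigma_l$ is nilpotent. ∎

*Proof of (b).* Apply Proposition 3.1 with $S=k$, $q=3$, and the nine lines in $k^3$ given by the base points. The ring $T$ has $21$ variables. Put $R=T_{\mathfrak m_T}$. For $L=DH-\sum(D-b_i)E_i$ with $b\in\mathbb N^9$, we obtain identifications
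$$(P^{(D)})_{(D;b)}=H^0(X,L).$$
They respect products, and multiplication by $t_i$ is the inclusion $H^0(L-E_i)\subset H^0(L)$.

The ideal $P^{(D)}$ vanishes in first degree less than $D$, and the $t_i$ are the only variables of first degree zero. So when all $b_i>0$, the component of degree $(D;b)$ of $P^{(D)}/\mathfrak m_TP^{(D)}$ is
$$H^0(L)\Big/\sum_iH^0(L-E_i).\tag{6}$$

For $m\ge1$, the class $C_m$ has $D=3m^2$ and all $b_i>0$. For each positive multiple $m$ of $3$, let $\sigma_m$ be a section with divisor $C_m$.

If $L=NC_m$, the only effective divisor in the class is $NC_m$, and no $E_i$ is a component of it. The denominator of (6) is then zero. So $\sigma_m$ is not nilpotent.

If $L=N(C_m+C_l)$ with $m\neq l$ and $N\gg0$, then $H^1(L-E_1-E_2)=0$ by Lemma 7.1 and Serre vanishing. Since $E_1\cap E_2=\emptyset$, the sequence
$$0\to\mathcal O_X(L-E_1-E_2)\to\mathcal O_X(L-E_1)\oplus\mathcal O_X(L-E_2)\to\mathcal O_X(L)\to0$$
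is exact. Hence (6) is zero, and $\sigma_m\sigma_l$ is nilpotent. This proves (5). ∎

## References

- **[B]** W. Bruns, *"Jede" endliche freie Auflösung ist freie Auflösung eines von drei Elementen erzeugten Ideals*, J. Algebra 39 (1976).
- **[C1]** S. D. Cutkosky, *Analytic spread of filtrations on two dimensional normal local rings*, arXiv:2203.05935.
- **[C2]** S. D. Cutkosky, *Rees algebras and the reduced fiber cone of divisorial filtrations on two dimensional normal local rings*, arXiv:2410.22512.
- **[C3]** S. D. Cutkosky, *The Proj of the Rees algebra of a graded family of ideals*, arXiv:2510.22097.
- **[CS]** S. D. Cutkosky and P. Sarkar, *Analytic spread of filtrations and symbolic algebras*, arXiv:2104.14463.
- **[D]** S. P. Dutta, *Symbolic powers, intersection multiplicity, and asymptotic behaviour of Tor*, J. London Math. Soc. (2) 28 (1983).
- **[DM]** H. Dao and J. Montaño, *Symbolic analytic spread: upper bounds and applications*, arXiv:1907.07081.
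- **[HHT]** J. Herzog, L. T. Hoa and N. V. Trung, *Asymptotic linear bounds for the Castelnuovo–Mumford regularity*, Trans. Amer. Math. Soc. 354 (2002).
- **[M]** J. Montaño, *The symbolic and divisorial analytic spreads are finite*, arXiv:2608.31155.
- **[MM]** E. W. Mayr and A. R. Meyer, *The complexity of the word problems for commutative semigroups and polynomial ideals*, Adv. Math. 46 (1982).
- **[Mu]** S. Mukai, *Counterexample to Hilbert's fourteenth problem for the 3-dimensional additive group*, RIMS preprint 1343 (2001).
- **[N]** M. Nagata, *On the 14-th problem of Hilbert*, Amer. J. Math. 81 (1959).
- **[R]** P. Roberts, *An infinitely generated symbolic blow-up in a power series ring and a new counterexample to Hilbert's fourteenth problem*, J. Algebra 132 (1990).
- **[Reg]** *The regularity function of symbolic powers of homogeneous ideals*, preprint, arXiv:2612.09107.
- **[Y]** C. K. Yap, *A new lower bound construction for commutative Thue systems with applications*, J. Symbolic Comput. 12 (1991).
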